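\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ND}{\mathcal{N}_{\rm D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.}\ }{\hfill$\square$\par\vspace{.2cm}}

\title{Divergence of the density of states\\ at chiral critical points in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The density of states of the random hopping model on the square and honeycomb lattices is shown to diverge at the center of the band when the disorder is strong. The number of states in $(0,E]$ is at least $E^\alpha$, with an exponent $\alpha$ that tends to zero as the disorder grows. This is a power-law form of the singularity predicted by Gade and Wegner. For the planar Dirac operator in a random vector potential, the exponent is determined exactly at every disorder strength, including the predicted freezing transition. In a random magnetic field, the integrated density of states of the Dirac operator has a Dyson spike of order $1/|\log E|$. The proofs use a topological obstruction to localization, a Mermin-Wagner argument for imaginary gauge transformations, and weighted estimates for the Cauchy transform.
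\end{abstract}

\section{Context and main results}

In a disordered chain with chiral symmetry, a transition between two topological phases can be detected in the density of states (DOS). At the transition, the integrated density of states (IDOS) near zero energy is of order $|\log E|^{-2}$. This is Dyson's spike \cite{Dys,KV}. De Moor, Sadel and Schulz-Baldes \cite{DSS} proved it with an error bound for generalized Su-Schrieffer-Heeger (SSH) chains, and showed that it turns into a power law away from the transition. Consequences for transport are studied in \cite{MS}. The proofs of the spike rely on tools specific to one dimension, such as the rotation number.

Singularities of this kind have been predicted in two dimensions since the early 1990s. According to Gade and Wegner \cite{GW,Gade}, the DOS of the random hopping model on a bipartite lattice diverges at zero energy. According to Ludwig, Fisher, Shankar and Grinstein \cite{LFSG}, a Dirac operator in a random vector potential has a power-law DOS whose exponent depends on the disorder. To our knowledge neither statement has been proved. This work establishes the first one at strong disorder and the second one at all disorder strengths.

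\vspace{.2cm}

The random hopping model acts on $\ell^2(\Z^2,\C^2)$ and is given by
\begin{equation}
\label{eq:K}
H\;=\;\begin{pmatrix}0&K\\K^*&0\end{pmatrix},
\qquad
(K\psi)(x)\;=\;\sum_{v\in S}t_{x,v}\,\psi(x+v)\,,
\qquad
t_{x,v}\;=\;\omega_{x,v}\,e^{\sigma\xi_{x,v}}\,.
\end{equation}
For $S=\{0,e_1,e_2\}$ this is nearest-neighbor hopping on the honeycomb lattice. For $S=\{0,e_1,e_2,e_1+e_2\}$ it is nearest-neighbor hopping on the square lattice. Both choices are allowed throughout, and the choice $S=\{0,e_1\}$ would give a stack of SSH chains. The number $\sigma>0$ is the disorder strength.

\vspace{.2cm}

\noindent{\bf Hypothesis:} {\it The $\xi_{x,v}$ are i.i.d.\ real random variables with a density that is continuous almost everywhere. Moreover $\E|\xi|<\infty$ and $\E(e^{s\xi})<\infty$ for all $s>0$. The $\omega_{x,v}$ are i.i.d.\ complex numbers of modulus one, independent of the $\xi_{x,v}$, with an arbitrary (possibly degenerate) distribution.}

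\vspace{.2cm}

This covers positive hoppings, random signs and random fluxes. It also covers uniformly distributed $\xi$, for which the $|t_{x,v}|$ are bounded above and below. If the hoppings with a given $v\in S$ are made dominant, then $H$ becomes a gapped insulator with winding vector $v$. The model \eqref{eq:K} is the symmetric point between these three or four topological phases.

Let $H_N$ be the restriction of $H$ to $\{1,\dots,N\}^2$. The normalized eigenvalue counting measure of $H_N$ almost surely converges weakly to a deterministic symmetric measure \cite{PF}. Its distribution function is the IDOS $\N$.

\begin{theorem}
\label{theo:hopping}
There is a constant $C$, depending only on the distribution of $\xi$, with the following property. For every $\sigma>0$ there is a constant $C_\sigma$ such that, for all sufficiently small $E>0$,
\begin{equation}
\label{eq:main}
E^{\,C(\sigma^{-1}+\sigma^{-2})}\;\leq\;\N(E)-\N(0)\;\leq\;C_\sigma\,|\log E|^{-1}\,.
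\end{equation}
In particular, for all large $\sigma$ the DOS diverges at zero energy, in the sense that $(\N(E)-\N(0))/E\to\infty$. For any given $\alpha>0$, the IDOS fails to be $\alpha$-H\"older continuous at $0$ once $\sigma$ is large enough.
\end{theorem}

The second model is the Dirac operator on $L^2(\mathbb{R}^2,\C^2)$,
$$
H_{\rm D}\;=\;\begin{pmatrix}0&D^*\\D&0\end{pmatrix},
\qquad
D\;=\;(-\imath\partial_1-A_1)+\imath(-\imath\partial_2-A_2)\,,
\qquad
B\;=\;\partial_1A_2-\partial_2A_1\,.
$$
Adding a mass term opens a gap, and the Hall conductances for the two signs of the mass differ by one. Thus $H_{\rm D}$ describes a quantum Hall transition \cite{LFSG}. Fix $g>0$ and a smooth radial probability density $\eta$ supported in the unit disc, and let $\Xi,\Xi_1,\Xi_2$ be independent white noises. Two kinds of disorder are considered:
\begin{itemize}
\item[(V)] the random vector potential $A_j=\sqrt g\,\eta*\Xi_j$ for $j=1,2$;
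\item[(M)] the random magnetic field $B=\sqrt g\,\eta*\Xi$, with any smooth vector potential $A$.
\end{itemize}
For a square $\Lambda$, let $N_\Lambda(E)$ be the maximal dimension of a subspace of $C_c^\infty(\Lambda)$ whose non-zero elements satisfy $\|Df\|<E\|f\|$. This is the number of Dirichlet eigenvalues of the Pauli operator $D^*D$ below $E^2$. By superadditivity,
\begin{equation}
\label{eq:ND}
\ND(E)\;:=\;\lim_{|\Lambda|\to\infty}\frac{\E(N_\Lambda(E))}{|\Lambda|}\;=\;\sup_\Lambda\frac{\E(N_\Lambda(E))}{|\Lambda|}
\end{equation}
exists. It is the number of states of $H_{\rm D}$ per unit area between $0$ and $E$.

\begin{theorem}
\label{theo:Dirac}
In case {\rm (V)} one has, for every $g>0$,
\begin{equation}
\label{eq:z}
\lim_{E\downarrow0}\frac{\log\ND(E)}{\log E}\;=\;\frac2z\,,
\qquad
z\;=\;\begin{cases}1+g/\pi\,,&g\leq2\pi\,,\\[2pt] \sqrt{8g/\pi}-1\,,&g\geq2\pi\,.\end{cases}
\end{equation}
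In case {\rm (M)} there are, for every $g>0$, constants $0<c<C$ such that for all small $E>0$
\begin{equation}
\label{eq:spike}
c\,|\log E|^{-1}\;\leq\;\ND(E)\;\leq\;C\,|\log E|^{-1}\,.
\end{equation}
\end{theorem}

Hence in case (V) the DOS has a pseudo-gap for $g<\pi$ and diverges for $g>\pi$, and its exponent is non-analytic at $g=2\pi$.

\vspace{.2cm}

Let us relate these results to earlier work. The review \cite{EM} covers the physics literature. For the hopping model, Gade \cite{Gade} predicted a DOS of the form $E^{-1}\exp(-c|\log E|^{a})$ with $a=\frac12$. Motrunich, Damle and Huse \cite{MDH} argued that $a=\frac23$, see also \cite{MRF}. These formulas say that the exponent of the IDOS is zero for every $\sigma>0$. Theorem~\ref{theo:hopping} falls short of that: it shows that the exponent is at most of order $1/\sigma$, and it gives a divergence only for large $\sigma$. The closest rigorous results known to us are \cite{KV2,BCD}. They determine the smallest eigenvalue of a honeycomb operator with Gamma distributed hoppings on a finite rhombus, and do not concern the IDOS.

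For the Dirac operator, the first line of \eqref{eq:z} was predicted in \cite{LFSG,NTW}. The second line reflects the freezing of the zero modes \cite{CMW} and was predicted in \cite{MDH,HL,MRF}. Case (M) is the quenched Schwinger model with an ultraviolet cutoff. A divergent DOS was predicted for it in \cite{CN,Smi} and observed numerically in \cite{DHNS}.

\vspace{.2cm}

The guiding picture is taken from \cite{MDH}: the disorder contains an imaginary gauge field whose potential is logarithmically correlated, and the extrema of this potential bind states of low energy. For the Dirac operator the gauge field is all there is, by the factorization of Aharonov and Casher \cite{AC}. The task is then to count small singular values of a weighted $\bar\partial$-operator, a problem studied for smooth deterministic weights in \cite{SV}. On the lattice the gauge field acts on another random operator, about which little is known. If that operator were localized, the gauge field would have little effect.

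The proof of Theorem~\ref{theo:hopping} therefore has two parts. Section~\ref{sec:winding} shows that the Green function on a torus cannot decay quickly, because this would quantize a winding number that the symmetry forces to be fractional. This is an obstruction of Lieb-Schultz-Mattis type \cite{LSM}; disordered versions are discussed in the physics literature \cite{FHEA,PSMW}. Section~\ref{sec:gauge} shows that on the scale $W$ a logarithmic well in the gauge potential, which amplifies a solution by $W^{\sigma/2}$, costs only a power of $W$ that is independent of $\sigma$. This is the Mermin-Wagner argument in the form of \cite{Pfi}. Bounded disorder is handled by moving clusters rigidly, in the spirit of \cite{Ric,MP}. Section~\ref{sec:hopping} combines the two parts, and Sections~\ref{sec:potential} to \ref{sec:magnetic} prove Theorem~\ref{theo:Dirac}.

The main remaining question is Gade's form of the singularity for the lattice model. It requires showing that the effective gauge disorder grows without bound with the length scale. It would also be interesting to know whether $|\log E|\,\ND(E)$ converges in case (M).

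\section{Winding numbers on a torus}
\label{sec:winding}

In Sections~\ref{sec:winding} to \ref{sec:hopping}, $W$ is an integer with $W\equiv1\bmod 6$. It is assumed to be large, depending on $\sigma$ and on the distribution of $\xi$. Unless stated otherwise, $K$ denotes the operator \eqref{eq:K} on the torus $\T=(\Z/W\Z)^2$, and $|x-y|$ is the distance on $\T$ in the maximum norm.

The determinant of $K$ is a polynomial in the moduli $|t_{x,v}|$ in which $\prod_x|t_{x,0}|$ has a non-zero coefficient. Hence $G=K^{-1}$ exists almost surely. Call $K$ {\it tame} if $|t_{x,v}|\leq W$ for all $x$ and $v$. Call it {\it localized} if it is tame and
$$
|G(x,y)|\;\leq\;W^{-3}\qquad\mbox{whenever }\;|x-y|\geq W/5\,.
$$

\begin{proposition}
\label{prop:deloc}
With probability at least $\frac1{10}$, the operator $K$ is tame and not localized.
\end{proposition}

The set $\{x\in\T:x_1=k\}$ will be called line $k$. Let $K_k$ be the part of $K$ formed by the hoppings $t_{x,v}$ with $x_1=k$ and $v_1=1$. Its rows lie in line $k$ and its columns in line $k+1$. Set
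$$
\nu\;=\;\Tr(K_kG)\,.
$$
This is the logarithmic derivative of $\det K$ with respect to a twist of the boundary condition.

\begin{lemma}
\label{lem:nu}
{\rm (i)} The number $\nu$ does not depend on $k$.

\noindent{\rm (ii)} If $K$ is localized, then $\nu$ lies within $8/W$ of an integer.

\noindent{\rm (iii)} If $K$ and $K'$ are localized and differ only in the rows belonging to at most $(W+1)/2$ consecutive lines, then $|\nu-\nu'|\leq16/W$.
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator function of the lines $k+1,\dots,l$. Then $K\chi-\chi K=K_k-K_l$, and therefore
\begin{equation}
\label{eq:comm}
G(K_k-K_l)G\;=\;\chi G-G\chi\,.
\end{equation}
Also $\Tr((K\chi-\chi K)G)=0$, which gives (i).

For (ii), take $l=k+(W-1)/2$ and let $\Pi$ be the projection onto line $k$. The operator $P=K_kG\Pi$ acts on the $W$-dimensional range of $\Pi$ and has trace $\nu$. One has $K_k\chi=K_k$ and $\chi\Pi=0$. Multiplying \eqref{eq:comm} by $K_k$ from the left and by $\Pi$ from the right thus gives
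$$
P^2-P\;=\;K_kGK_lG\Pi\,.
$$
On the right, both factors $G$ connect lines at distance at least $W/5$. The corresponding blocks have norm at most $W\cdot W^{-3}$, and $\|K_k\|,\|K_l\|\leq2W$. Hence $\|P^2-P\|\leq4W^{-2}$. Every eigenvalue of $P$ then lies within $8W^{-2}$ of $0$ or $1$, and summing over the eigenvalues gives (ii).

For (iii), choose $k$ in the middle of the unchanged lines. Then $K'_k=K_k$, and
$$
\nu-\nu'\;=\;\Tr\big(K_kG(K'-K)G'\big)\,.
$$
This trace has at most $2W\cdot4W^2$ non-zero terms. In each of them, both Green functions are evaluated at points at distance at least $W/5$, so each term is at most $2W^2\cdot W^{-6}$ in modulus.
\end{proof}

\begin{lemma}
\label{lem:fraction}
For every $n\in\Z$ one has $\P(|\nu-n|<\frac13)\leq\frac23$.
\end{lemma}

\begin{proof}
For $v\in S$ set $J_v=W^{-1}\sum_xt_{x,v}G(x+v,x)$. Then $\sum_vJ_v=W^{-1}\Tr(KG)=W$, and averaging the definition of $\nu$ over $k$ gives $\nu=\sum_vv_1J_v$.

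Suppose that $v\mapsto Uv+c$ permutes $S$, where $U\in\mathrm{GL}(2,\Z)$ and $c\in\Z^2$. The relabelled operator $\widetilde K(Ux,Uy+c)=K(x,y)$ has the same distribution as $K$, and $\widetilde J_{Uv+c}=J_v$.

On the honeycomb lattice, the cyclic permutation $0\mapsto e_1\mapsto e_2\mapsto0$ is of this form. Hence $J_0$, $J_{e_1}$ and $J_{e_2}$ are all distributed like $\nu$. On the square lattice, the map $v\mapsto e_1+e_2-v$ shows that $W-\nu$ is distributed like $\nu$. In both cases $W$ is a sum of $p$ random variables distributed like $\nu$, with $p\in\{2,3\}$. If the claim failed, all of them would satisfy $|\cdot-\,n|<\frac13$ simultaneously with positive probability. This forces $W=pn$, contradicting $W\equiv1\bmod6$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:deloc}]
Let $\delta$ be the probability that $K$ is not localized. Obtain $K'$ from $K$ by resampling the rows in $(W+1)/2$ consecutive lines, and $K''$ from $K'$ by resampling the remaining rows. The three operators have the same distribution, and $K''$ is independent of $K$.

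With probability at least $1-3\delta$ all three are localized. By Lemma~\ref{lem:nu}, $\nu$ and $\nu''$ are then at distance less than $\frac13$ from the same integer. Independence and Lemma~\ref{lem:fraction} give
$$
1-3\delta\;\leq\;\sum_{n\in\Z}\P\big(|\nu-n|<\tfrac13\big)^2\;\leq\;\tfrac23\,,
$$
so $\delta\geq\frac19$. Finally, the probability that $K$ is not tame is at most $4W^2\cdot W^{-3}\,\E(e^{3\sigma\xi})$, which tends to $0$.
\end{proof}

\section{Imaginary gauge transformations}
\label{sec:gauge}

For real functions $u_{\rm r}$ and $u_{\rm c}$ on $\T$, the operator $e^{\sigma u_{\rm r}}Ke^{-\sigma u_{\rm c}}$ is again of the form \eqref{eq:K}, with $\xi_{x,v}$ replaced by $\xi_{x,v}+u_{\rm r}(x)-u_{\rm c}(x+v)$. This section bounds the probabilistic cost of such a change. All constants in it depend only on the distribution of $\xi$.

\begin{proposition}
\label{prop:gauge}
There is a constant $C_0$ such that the following holds for $\beta\geq1$ and for $W$ large, depending on $\beta$. On an enlarged probability space there are random functions $u_{\rm r},u_{\rm c}$ and an event $\mathcal G$ with $\P(\mathcal G)\geq1-W^{-3}$ such that:

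\noindent{\rm (i)} On $\mathcal G$ one has $u_{\rm c}(0)=\frac\beta2\log(W/20)$, and $u_{\rm r}(x)=0$ for $|x|\geq W/15$.

\noindent{\rm (ii)} For every measurable set $\mathcal E$ of matrices, $K'=e^{\sigma u_{\rm r}}Ke^{-\sigma u_{\rm c}}$ satisfies
$$
\P(K\in\mathcal E)\;\geq\;W^{-C_0\beta^2}\;\P\big(\mathcal G\cap\{K'\in\mathcal E\}\big)^2\,.
$$
\end{proposition}

The density of $\xi$ agrees almost everywhere with its lower semicontinuous envelope. Its tenth root is therefore almost everywhere an increasing limit of non-negative Lipschitz functions of compact support. It follows that the density dominates $\frac78h$, where $h=\zeta^{10}$ is a probability density and $\zeta\geq0$ has compact support and a Lipschitz constant $L_0$. For $|a|\leq1$ let $I_a=\{y:\zeta(y)>2L_0|a|\}$.

\begin{lemma}
\label{lem:shift}
For $|a|\leq1$,
$$
\int_{\mathbb{R}\setminus I_a}h(y)\,dy\;\leq\;C|a|^{10}\,,
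\qquad
\int_{I_a}\frac{h(y)^2}{h(y+a)}\,dy\;\leq\;1+Ca^2\,.
$$
\end{lemma}

\begin{proof}
Write $h_a(y)=h(y+a)$. Outside $I_a$, both $h$ and $h_a$ are at most $C|a|^{10}$, and their supports are bounded. This gives the first claim, and also $\int_{I_a}(2h-h_a)\leq1+C|a|^{10}$. On $I_a$ the ratio $\zeta(y+a)/\zeta(y)$ lies in $[\frac12,\frac32]$, so $(h-h_a)^2/h_a\leq Ca^2\zeta^8$. The second claim now follows from $h^2/h_a=(h-h_a)^2/h_a+2h-h_a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gauge}]
Consider the bipartite graph whose vertices are the rows and columns of $K$. The edge $e=(x,v)$ joins row $x$ to column $x+v$, and all degrees are at most $4$. Generate the $\xi_e$ in two steps. First declare each edge {\it frozen} with probability $\frac18$, independently. Then draw $\xi_e$ from $h$ on the unfrozen edges, and from the remaining part of the distribution on the frozen ones. Let $\mathcal F$ be the $\sigma$-algebra generated by the set of frozen edges, the values of $\xi$ on them, and all phases $\omega$.

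Put $R=W/20$ and $d(x)=\max(|x|,\sqrt R)$, and let
$$
\varphi(x)\;=\;\beta\,\max\big(0,\,\log(R/d(x))\big)\,.
$$
To each vertex assign the maximum of $\varphi$ over the positions of the vertices in its frozen cluster. This defines $u_{\rm r}$ on the rows and $u_{\rm c}$ on the columns. The shifts $a_e=u_{\rm r}(x)-u_{\rm c}(x+v)$ are $\mathcal F$-measurable and vanish on frozen edges.

Let $\ell=\lceil\log^2W\rceil$. For each vertex, consider the maximal length of a self-avoiding frozen path starting there, truncated at $\ell$. It is at least $n$ with probability at most $4^n8^{-n}=2^{-n}$. Let $r_e$ be one plus the sum of these lengths at the two ends of $e=(x,v)$, and write $d_e=d(x)$.

Let $\mathcal G_1$ be the event that no self-avoiding frozen path has length $\ell$. Then $\P(\mathcal G_1^c)\leq2W^22^{-\ell}$. On $\mathcal G_1$ claim (i) holds, and since $\ell$ is much smaller than $\sqrt R$,
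\begin{equation}
\label{eq:ae}
|a_e|\;\leq\;C\beta\,r_e/d_e\;\leq\;1\,.
\end{equation}

The sum $\Sigma=\sum_er_e^2/d_e^2$ has expectation at most $C\log W$. Changing the status of one edge $e$ affects at most $C\ell^2$ terms, and so changes $\Sigma$ by at most $C\ell^4/d_e^2$. The squares of these bounds add up to at most $C\ell^8/R$. By the bounded differences inequality, the event $\mathcal G_2=\{\Sigma\leq\E(\Sigma)+1\}$ fails with probability at most $\exp(-cR/\ell^8)$.

Let $\mathcal G_3$ be the event that $\xi_e\in I_{a_e}$ for all unfrozen $e$. On $\mathcal G_1$, Lemma~\ref{lem:shift} and \eqref{eq:ae} give
$$
\P(\mathcal G_3^c\,|\,\mathcal F)\;\leq\;C(\beta\ell)^{10}\sum_ed_e^{-10}\;\leq\;C(\beta\ell)^{10}R^{-4}\,.
$$
Thus $\mathcal G=\mathcal G_1\cap\mathcal G_2\cap\mathcal G_3$ has probability at least $1-W^{-3}$.

Now condition on $\mathcal F$, on the event $\mathcal G_1\cap\mathcal G_2$, and regard $\mathcal E$ as a set of values $y=(y_e)$ of the unfrozen variables. By the Cauchy-Schwarz inequality,
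\begin{align*}
\P\big(\mathcal G_3\cap\{K'\in\mathcal E\}\,\big|\,\mathcal F\big)^2
&\;=\;\Big(\int\one_{\mathcal E}(y+a)\prod_e\one_{I_{a_e}}(y_e)\,h(y_e)\,dy_e\Big)^2\\
&\;\leq\;\Big(\int\one_{\mathcal E}(y+a)\prod_eh(y_e+a_e)\,dy_e\Big)\;\prod_e\int_{I_{a_e}}\frac{h(y_e)^2}{h(y_e+a_e)}\,dy_e\,.
\end{align*}
The first factor equals $\P(K\in\mathcal E\,|\,\mathcal F)$. By Lemma~\ref{lem:shift} and \eqref{eq:ae}, the second is at most $\exp(C\beta^2\Sigma)\leq W^{C_0\beta^2}$. Taking expectations and using Jensen's inequality gives (ii).
\end{proof}

\section{Bounds on the IDOS of the hopping model}
\label{sec:hopping}

Set
$$
\beta\;=\;\max(1,24/\sigma)\,,\qquad\mu\;=\;\beta\sigma\;\geq\;24\,,\qquad\lambda\;=\;W^{\mu/4}\,,\qquad E_W\;=\;2W^3/\lambda\,.
$$
Let $\mathcal Q_y$ be the event that there is a non-zero $\psi$, supported in $\{|x-y|\leq W/4\}$, with $\|K\psi\|\leq E_W\|\psi\|$.

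\begin{proposition}
\label{prop:quasi}
$\P(\mathcal Q_0)\geq W^{-C_0\beta^2-5}$.
\end{proposition}

\begin{proof}
Suppose that $K$ is tame and not localized. Then $\|K\|\leq4W$, and there is a point $y$ such that the function $f=G(\cdot,y)$ and its maxima $M(r)=\max\{|f(x)|:|x-y|\geq r\}$ satisfy
$$
Kf\;=\;\delta_y\,,\qquad M(W/5)\;>\;W^{-3}\,.
$$
There are two cases.

{\it Case 1:} $M(W/10)>\lambda M(W/5)$. Let $\psi$ be the restriction of $f$ to $\{|x-y|\leq W/4\}$. The maximum $M(W/10)$ is attained in this set, so $\|\psi\|>\lambda M(W/5)$. Moreover
$$
\|K\psi\|\;\leq\;1+\|K\|\,\|f-\psi\|\;\leq\;1+4W^2M(W/5)\;\leq\;2W^3M(W/5)\,.
$$
Hence $\mathcal Q_y$ occurs.

{\it Case 2:} $M(W/10)\leq\lambda M(W/5)$. Let $w$ be a point where $M(W/5)$ is attained, and let $\psi$ be the restriction of $f/f(w)$ to $\{|x-w|\leq W/10\}$. This set has distance at least $W/10$ from $y$. Therefore $|\psi|\leq\lambda$, and
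\begin{equation}
\label{eq:B}
\psi(w)=1\,,\qquad K\psi(x)=0\;\mbox{ for }|x-w|\leq W/15\,,\qquad\|K\psi\|\leq4W^2\lambda\,.
\end{equation}
Let $\mathcal B_w$ be the event that some $\psi$ supported in $\{|x-w|\leq W/10\}$ satisfies \eqref{eq:B}.

By Proposition~\ref{prop:deloc} and translation invariance, at least one of $\mathcal Q_0$ and $\mathcal B_0$ has probability $\geq W^{-2}/20$. If it is $\mathcal Q_0$, the proof is complete. Otherwise apply Proposition~\ref{prop:gauge}. On $\mathcal B_0\cap\mathcal G$, the function $\psi'=e^{\sigma u_{\rm c}}\psi$ satisfies
$$
K'\psi'\;=\;e^{\sigma u_{\rm r}}K\psi\;=\;K\psi\,,\qquad\|\psi'\|\;\geq\;|\psi'(0)|\;=\;(W/20)^{\mu/2}\,.
$$
The first identity holds because $u_{\rm r}$ vanishes on the support of $K\psi$. For large $W$ it follows that
$$
\frac{\|K'\psi'\|}{\|\psi'\|}\;\leq\;4\cdot20^{\mu/2}\,W^2/\lambda\;\leq\;E_W\,.
$$
So $K'$ lies in the set of matrices that defines $\mathcal Q_0$. Proposition~\ref{prop:gauge}(ii) now gives $\P(\mathcal Q_0)\geq W^{-C_0\beta^2}(W^{-2}/20-W^{-3})^2$, which implies the claim.
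\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:hopping}]
Let $K_N$ now be the restriction of the operator \eqref{eq:K} on $\Z^2$ to $\{1,\dots,N\}^2$, and let $s_j$ be its singular values. The eigenvalues of $H_N$ are the numbers $\pm s_j$.

The upper bound is the argument of Craig and Simon \cite{CS}. The matrix $K_N$ is triangular in the lexicographic order, so $\sum_j\log s_j=\sigma\sum_x\xi_{x,0}$. For $E<1$ this implies
$$
|\log E|\;\#\{j:s_j<E\}\;\leq\;\sum_js_j^2\,-\,\sigma\sum_x\xi_{x,0}\,.
$$
The expectation of the right side is at most $C_\sigma N^2$. This proves the upper bound in \eqref{eq:main}, and shows that the limiting measure has no atom at $0$. By weak convergence and symmetry it follows that, almost surely,
\begin{equation}
\label{eq:count}
\N(E)-\N(0)\;\geq\;\limsup_{N\to\infty}\;\frac{\#\{j:s_j\leq E\}}{2N^2}\,.
\end{equation}

The event $\mathcal Q_0$ involves only the hoppings attached to the box $\{|x|\leq W/4\}$, so it has the same probability on $\Z^2$ as on $\T$. On $\Z^2$ the events $\mathcal Q_y$ with $y\in W\Z^2$ are independent. The associated functions $\psi$ have disjoint supports, and so do their images $K\psi$. By the min-max principle, the number of $s_j\leq E_W$ is at least the number of these events that occur with their box inside $\{1,\dots,N\}^2$. The law of large numbers, \eqref{eq:count} and Proposition~\ref{prop:quasi} give
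$$
\N(E_W)-\N(0)\;\geq\;\tfrac12\,W^{-C_0\beta^2-7}\;\geq\;W^{-C_0\beta^2-8}\,.
$$
Since $\mu\geq24$, one has $E_W\leq2W^{-\mu/8}$. For small $E$ one can therefore choose an admissible $W\leq E^{-9/\mu}$ with $E_W\leq E$. Then $\N(E)-\N(0)\geq E^\alpha$, where
$$
\alpha\;=\;\frac{9\,(C_0\beta^2+8)}{\beta\sigma}\;\leq\;9\,(C_0+8)\Big(\frac1\sigma+\frac{24}{\sigma^2}\Big)\,.
$$
This is the lower bound in \eqref{eq:main}.
\end{proof}

\noindent{\bf Remark:} The lattice symmetry entered only through Lemma~\ref{lem:fraction}, and it can be replaced by a change of the topological phase. Let $\xi$ be bounded, and multiply $t_{x,v}$ by positive factors $b_v(s)$ that are continuous in $s\in[0,1]$. Suppose that the hoppings with $v=0$ uniformly dominate the sum of the others at $s=0$, and that those with $v=e_1$ do so at $s=1$. A Neumann series shows that $\nu$ is exponentially close to $0$ in the first case and to $W$ in the second. The sets $\{s:\P(|\nu-n|<\frac13)>\frac23\}$, $n\in\Z$, are open and disjoint, and two of them are non-empty. Hence for each large $W$ the conclusion of Lemma~\ref{lem:fraction} holds at some $s$. The lower bound in \eqref{eq:main} therefore holds for $\sup_s(\N_s(E)-\N_s(0))$ along every such path. \hfill$\diamond$

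\section{Scalar potentials for the Dirac operator}
\label{sec:potential}

From now on $\mathbb{R}^2$ is identified with $\C$, $|x|$ is the Euclidean norm, and $\bar\partial=\frac12(\partial_1+\imath\partial_2)$. Constants may depend on $g$ and $\eta$. Dudley's entropy bound, Gaussian concentration and the Cameron-Martin formula are used in their standard forms \cite{AT}.

Let $\D$ be a disc of radius $r\geq1$, and let $\phi$ be a real function with $-\Delta\phi=B$ on $\D$. Then $A-(\partial_2\phi,-\partial_1\phi)$ is a gradient on $\D$. After a unitary gauge transformation one thus has
\begin{equation}
\label{eq:AC}
D\;=\;-2\imath\,e^{\phi}\,\bar\partial\,e^{-\phi}\qquad\mbox{on }\D\,.
\end{equation}
A right inverse of $\bar\partial$ is the Cauchy transform $\mathcal Ch(x)=\frac1\pi\int\frac{h(y)}{x-y}\,d^2y$. By the Schur test its norm on $L^2(\D)$ is at most $Cr$. To the pair $(\D,\phi)$ associate
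\begin{equation}
\label{eq:T}
m\;=\;\sup_\D|\phi|\,,\qquad T\;=\;e^\phi\,\mathcal C\,e^{-\phi}\;\mbox{ on }L^2(\D)\,,\qquad\tau\;=\;\|T\|\;\leq\;Cr\,e^{2m}\,.
\end{equation}

The rest of this section concerns case (V). Let $\Phi=-\frac1{2\pi}\log|\cdot|*\eta$, and let $2\D$ be the concentric disc of radius $2r$. The potential of $\D$ is chosen as
$$
\phi(x)\;=\;\sqrt g\int_{2\D}\big(\partial_1\Phi(x-w)\,\Xi_2(dw)-\partial_2\Phi(x-w)\,\Xi_1(dw)\big)\,.
$$
It satisfies $-\Delta\phi=B$ on $\D$, because $-\Delta\Phi=\eta$ is supported in the unit disc.

\begin{lemma}
\label{lem:cov}
Uniformly in $r\geq1$, $x,y\in\D$ and $t>0$,
$$
\E\big(\phi(x)\phi(y)\big)\;=\;\frac g{2\pi}\log\frac r{1+|x-y|}+\mathcal O(1)\,,
\qquad
\E\big((\phi(x)-\phi(y))^2\big)\;\leq\;C|x-y|^2\,,
$$
and $\P(m>t)\leq Cr^2\exp(-ct^2/\log(2r))$.
\end{lemma}

\begin{proof}
The covariance equals $g\int_{2\D}\nabla\Phi(x-w)\cdot\nabla\Phi(y-w)\,d^2w$. The field $\nabla\Phi(w)$ is bounded, and equals $-w/(2\pi|w|^2)$ for $|w|\geq1$. Put $\delta=1+|x-y|$. The region $|w-x|\leq2\delta$ contributes $\mathcal O(1)$. Outside of it the integrand is $(2\pi|w-x|)^{-2}(1+\mathcal O(\delta/|w-x|))$. Since the boundary of $2\D$ has distance between $r$ and $3r$ from $x$, the first claim follows. The second holds because the second derivatives of $\Phi$ are square integrable. By Dudley's bound, the oscillation of $\phi$ on a unit square then has bounded expectation. Gaussian concentration and a union bound over unit squares give the last claim.
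\end{proof}

Set $\gamma=\sqrt{2g/\pi}$, so that the exponent in \eqref{eq:z} satisfies
$$
z+1\;=\;2+\tfrac12\gamma^2\;\;\mbox{ for }\gamma\leq2\,,\qquad z+1\;=\;2\gamma\;\;\mbox{ for }\gamma\geq2\,.
$$
Let $U\subset\D$ be a convex set of diameter at most $C\rho$ and area at least $c\rho^2$, where $\rho\geq1$. Let $\phi_U$ be the average of $\phi$ over $U$, and put $Y=2(\phi-\phi_U)/\gamma$. Averaging the covariance in Lemma~\ref{lem:cov} over $U$ gives
\begin{equation}
\label{eq:Y}
\E\big(Y(x)Y(y)\big)\;=\;\log\frac\rho{1+|x-y|}+\mathcal O(1)\,,\qquad x,y\in U\,.
\end{equation}
The following moment bound from the theory of Gaussian multiplicative chaos will be used \cite{Kah,RV}. If a continuous centered Gaussian field on $U$ satisfies \eqref{eq:Y}, and if $0<\gamma<2$ and $1<p<4/\gamma^2$, then
\begin{equation}
\label{eq:GMC}
\E\Big(\Big(\rho^{-2}\int_Ue^{\gamma Y-\frac12\gamma^2\E(Y^2)}\Big)^p\Big)\;\leq\;C\,,
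\end{equation}
uniformly in $\rho$. The next lemma is the familiar freezing transition, in the form needed here.

\begin{lemma}
\label{lem:chaos}
Let $q=2/z$ and $Z=\int_Ue^{\gamma Y}$. Then $\E(Z^q)\leq C\rho^{q(z+1)}$, and $\E(\log Z)\geq(z+1-o(1))\log\rho$ as $\rho\to\infty$. The same holds with $-Y$ in place of $Y$.
\end{lemma}

\begin{proof}
First let $\gamma<2$. Then $q<4/\gamma^2$, and the first claim follows from \eqref{eq:GMC}. Moreover $\E(Z)$ is of order $\rho^{z+1}$. By \eqref{eq:GMC} and the Paley-Zygmund inequality, $Z$ lies between two constant multiples of $\rho^{z+1}$ with probability bounded below. Gaussian concentration shows that $\log Z$ has variance $\mathcal O(\log\rho)$. Hence
\begin{equation}
\label{eq:free}
\E(\log Z)\;=\;\big(2+\tfrac12\gamma^2+o(1)\big)\log\rho\,,\qquad\gamma<2\,.
\end{equation}

Now let $\gamma\geq2$. For fixed $Y$, the left side of \eqref{eq:free} is a convex function of $\gamma$. Extrapolate linearly from two values $\gamma_1<\gamma_2<2$ and let them tend to $2$. This gives $\E(\log Z)\geq(2\gamma-o(1))\log\rho$.

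For the moment bound, cut $U$ along the unit grid into at most $C\rho^2$ cells. Let $x_i$ be a point of the $i$th cell and $Y_i^*$ the supremum of $Y$ on it. Weighting the measure by $e^{2Y(x_i)}$ shifts the increments $Y(x)-Y(x_i)$ in that cell by a bounded amount, due to \eqref{eq:Y}. Together with Lemma~\ref{lem:cov} this gives $\E(e^{2Y_i^*})\leq C\,\E(e^{2Y(x_i)})\leq C\rho^2$. As $Z^{2/\gamma}\leq\sum_ie^{2Y_i^*}$, it follows that $\E(Z^{2/\gamma})\leq C\rho^4$. Finally $q\leq2/\gamma$, so Jensen's inequality gives $\E(Z^q)\leq C\rho^{2\gamma q}$.
\end{proof}

\begin{lemma}
\label{lem:tau}
With $q=2/z$ one has $\E(\tau^q)\leq Cr^2\log^2(2r)$.
\end{lemma}

\begin{proof}
Write $T=\sum_\rho T_\rho$, where $\rho$ runs over the powers of $2$ in $[1,4r]$. Here $T_1$ is the part of the kernel with $|x-y|\leq1$, and $T_\rho$ is the part with $\rho/2<|x-y|\leq\rho$ for $\rho\geq2$.

For each square $Q$ of a grid of side $\rho$ that meets $\D$, let $U=\D\cap3Q$. There are at most $C(r/\rho)^2$ such sets. They are of the kind considered above and have bounded overlap. As $\one_QT_\rho=\one_QT_\rho\one_U$, one has $\|T_\rho\|\leq C\max_Q\|\one_QT_\rho\|$. For $\rho\geq2$, the Hilbert-Schmidt norm gives
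$$
\|\one_QT_\rho\|\;\leq\;\frac C\rho\,\Big(\int_Ue^{\gamma Y}\int_Ue^{-\gamma Y}\Big)^{1/2}\,.
$$
By the Cauchy-Schwarz inequality and Lemma~\ref{lem:chaos}, the $q$th moment of this quantity is at most $C\rho^{qz}=C\rho^2$. For $\rho=1$ the norm is at most $C\exp(\sup_U\phi-\inf_U\phi)$, which has bounded moments. Summing over $Q$ gives $\E(\|T_\rho\|^q)\leq Cr^2$ for each $\rho$. There are at most $C\log(2r)$ values of $\rho$, and $q<2$, so the claim follows.
\end{proof}

\section{Upper bound on the IDOS of the Dirac operator}
\label{sec:upper}

The energies of interest are much smaller than the inverse size of the states. Localization with a partition of unity is therefore too crude. The local estimate below has no cutoff error. Instead it discards a few holomorphic degrees of freedom in each disc. Let $\mathsf n(T,s)$ be the number of singular values of $T$ above $s$.

\begin{lemma}
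\label{lem:local}
Let $s>0$ and $0<\epsilon\leq1$. There are at most $\mathsf n(T,s)+\lceil3m+\log_2(1/\epsilon)\rceil$ linear conditions on $f\in C_c^\infty(\C)$ under which
$$
\|f\|_{L^2(\frac12\D)}\;\leq\;s\,\|Df\|_{L^2(\D)}\,+\,\epsilon\,\|f\|_{L^2(\D)}\,.
$$
\end{lemma}

\begin{proof}
Work in the gauge \eqref{eq:AC} and set $f_1=\frac\imath2\,T(Df)$. Then $f=f_1+e^\phi h$ on $\D$, where $h$ is holomorphic and depends linearly on $f$. Imposing $\mathsf n(T,s)$ linear conditions on $Df$ ensures $\|f_1\|_{L^2(\D)}\leq\frac s2\|Df\|_{L^2(\D)}$.

Further require that $h$ vanishes to order $k=\lceil3m+\log_2(1/\epsilon)\rceil$ at the center of $\D$. Orthogonality of the monomials gives $\|h\|_{L^2(\frac12\D)}\leq2^{-k}\|h\|_{L^2(\D)}$. Since $2^{-k}e^{2m}\leq\epsilon$,
$$
\|e^\phi h\|_{L^2(\frac12\D)}\;\leq\;\epsilon\,\|e^\phi h\|_{L^2(\D)}\;\leq\;\epsilon\,\|f\|_{L^2(\D)}+\|f_1\|_{L^2(\D)}\,.
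$$
Adding the bound on $f_1$ completes the proof.
\end{proof}

Let $L\geq2$ be a power of $2$, and consider the dyadic squares with sides $\ell=1,2,4,\dots,L$. To a square of side $\ell$ attach the concentric disc of radius $2\ell$ with its potential, and denote the quantities \eqref{eq:T} by $m_\ell$ and $\tau_\ell$. Each point lies in at most $\kappa=25\log_2(2L)$ of these discs. Set
$$
\epsilon\;=\;\frac1{2\sqrt\kappa}\,,\qquad s\;=\;\frac\epsilon E\,,\qquad k_\ell\;=\;\lceil3m_\ell+\log_2(1/\epsilon)\rceil\,.
$$
The next result holds for any translation covariant choice of the potentials, and will also be used in case (M).

\begin{proposition}
\label{prop:upper}
If $s\geq1$, then
\begin{equation}
\label{eq:upper}
\ND(E)\;\leq\;\frac{\E(k_L)}{L^2}\,+\,\sum_{\ell<L}\frac{\E\big(k_\ell\,\one\{\tau_{2\ell}>s\}\big)}{\ell^2}\,+\,C\,\E\big(e^{4m_1}\one\{\tau_1>s\}\big)\,.
\end{equation}
In the sum, $\tau_{2\ell}$ belongs to the parent of the square of side $\ell$, and the expectation includes an average over the four children.
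\end{proposition}

\begin{proof}
Let $\Lambda$ be a square made up of dyadic squares of side $L$. Starting with these, subdivide a square whenever its disc has $\tau>s$, and stop at side $1$. This produces a partition of $\Lambda$. Each of its squares either has side $L$ or has a parent with $\tau>s$.

Impose the conditions of Lemma~\ref{lem:local} for the discs of all squares in the partition. Each square lies in the inner half of its disc. Hence every $f\in C_c^\infty(\Lambda)$ satisfying the conditions obeys
$$
\|f\|^2\;\leq\;2\kappa\big(s^2\|Df\|^2+\epsilon^2\|f\|^2\big)\;=\;\tfrac12E^{-2}\|Df\|^2+\tfrac12\|f\|^2\,,
$$
that is, $\|Df\|\geq E\|f\|$. So $N_\Lambda(E)$ is at most the number of conditions.

The term $\mathsf n(T,s)$ vanishes except for unit squares with $\tau_1>s$. On a disc of radius $2$, the Cauchy transform is bounded from $L^2$ to $H^1$. It therefore has at most $C\delta^{-2}$ singular values above $\delta$, which gives $\mathsf n(T,s)\leq Ce^{4m_1}$. Taking expectations yields \eqref{eq:upper}.
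\end{proof}

\begin{proof}[Proof of the upper bound on $\ND$ in case (V)]
Write $\Gamma=|\log E|$ and take $L\in[1/E,2/E)$, so that $\kappa\leq C\Gamma$. By \eqref{eq:T} and Lemma~\ref{lem:cov}, the last term in \eqref{eq:upper} is at most $Ce^{-c\Gamma^2}$. By the same lemma there is a constant $C'$ such that $\E(k_\ell\one\{k_\ell>C'\Gamma\})\leq E^3$ for all $\ell\leq L$. Lemma~\ref{lem:tau} and Markov's inequality give
$$
\P(\tau_{2\ell}>s)\;\leq\;C\ell^2\,\Gamma^2s^{-2/z}\;\leq\;C\ell^2\,\Gamma^3E^{2/z}\,.
$$
The sum in \eqref{eq:upper} has at most $C\Gamma$ terms, and $z>1$. Therefore
$$
\ND(E)\;\leq\;C\,|\log E|^5\,E^{2/z}
$$
for all small $E$.
\end{proof}

\section{Lower bound on the IDOS of the Dirac operator}
\label{sec:lower}

This section completes case (V). The trial state has sources in regions where $\phi$ is low, and most of its weight in a region where $\phi$ is high. A logarithmic number of sources suffices to make it decay quickly.

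\vspace{.2cm}

\begin{proof}[Proof of the lower bound on $\ND$ in case (V)]
Fix $0<\delta<z/2$. Let $\D$ be the disc of radius $L$ around $0$, with its potential $\phi$. By Lemma~\ref{lem:cov} there is a constant $C_1$ such that
\begin{equation}
\label{eq:m}
m\;\leq\;C_1\log L
\end{equation}
with probability tending to $1$ as $L\to\infty$. Set $k=\lceil(C_1+z+1)\log L\rceil$ and $\rho=L/k^3$. For $j=0,\dots,k$, let $Q_j$ be the axis-parallel square of side $\rho$ centered at the real point $jL/(10k)$, and let $Q_j'=Q_j+3\rho$. For large $L$ all these squares lie in $\frac18\D$.

If $U$ is one of them, then $\E(\phi_U)=0$ and $\log\rho=(1-o(1))\log L$. Lemma~\ref{lem:chaos} thus gives $\E(\log\int_Ue^{\pm2\phi})\geq(z+1-o(1))\log L$. As a function of the white noise, this logarithm has Lipschitz constant at most $C\sqrt{\log L}$. By Gaussian concentration and a union bound over the $2k+2$ squares,
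\begin{equation}
\label{eq:masses}
\int_{Q_j}e^{-2\phi}\;\geq\;L^{z+1-\delta}\,,\qquad\int_{Q_j'}e^{2\phi}\;\geq\;L^{z+1-\delta}\,,\qquad j=0,\dots,k\,,
\end{equation}
with probability tending to $1$. From now on assume \eqref{eq:m} and \eqref{eq:masses}.

Let $h_j$ be the probability density proportional to $\one_{Q_j}e^{-2\phi}$. There are $k+1$ of these functions, so one can choose $h=\sum_j\alpha_jh_j$ with $\max_j|\alpha_j|=1$ and
$$
\int y^ih(y)\,d^2y\;=\;0\,,\qquad i=0,\dots,k-1\,.
$$
Let $F=\mathcal Ch$. Three estimates are needed. First, \eqref{eq:masses} gives
\begin{equation}
\label{eq:source}
\|e^\phi h\|^2\;=\;\sum_j|\alpha_j|^2\Big(\int_{Q_j}e^{-2\phi}\Big)^{-1}\;\leq\;(k+1)\,L^{-(z+1-\delta)}\,.
\end{equation}
Second, expanding the Cauchy kernel and using the vanishing moments,
\begin{equation}
\label{eq:tail}
|F(x)|\;=\;\frac1\pi\,\Big|\int\frac{y^k\,h(y)}{x^k(x-y)}\,d^2y\Big|\;\leq\;\frac{Ck\,4^{-k}}L\qquad\mbox{for }|x|\geq L/2\,.
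\end{equation}
Third, let $j$ be an index with $|\alpha_j|=1$. For $x\in Q_j'$ and $y\in Q_j$ the real part of $(x-y)^{-1}$ is at least $2/(17\rho)$, so $|\mathcal Ch_j(x)|\geq ck^3/L$. The other $k$ squares have distance at least $L/(20k)$ from $x$, and together contribute at most $Ck^2/L$ to $|F(x)|$. Hence, for large $L$,
\begin{equation}
\label{eq:peak}
|F|\;\geq\;1/L\qquad\mbox{on }Q_j'\,.
\end{equation}

Choose $\chi\in C_c^\infty(\D)$ equal to $1$ on $\frac12\D$, with $|\nabla\chi|\leq C/L$. In the gauge \eqref{eq:AC} put $f=\chi e^\phi F$. This function lies in $H^1$ and has compact support in $\D$, so it can be approximated by smooth functions. By \eqref{eq:masses} and \eqref{eq:peak},
$$
\|f\|\;\geq\;L^{-1}\,L^{(z+1-\delta)/2}\,.
$$
By \eqref{eq:m}, \eqref{eq:source}, \eqref{eq:tail} and the choice of $k$,
$$
\|Df\|\;\leq\;2\,\|e^\phi h\|+2\,\|e^\phi F\,\bar\partial\chi\|\;\leq\;C\sqrt k\;L^{-(z+1-\delta)/2}\,.
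$$
Thus $\|Df\|<L^{-z+2\delta}\|f\|$ for large $L$. This happens with probability at least $\frac12$, and \eqref{eq:ND}, applied to the square circumscribing $\D$, gives
$$
\ND\big(L^{-z+2\delta}\big)\;\geq\;\tfrac18\,L^{-2}\,.
$$
As $\delta$ is arbitrarily small, this and the upper bound of Section~\ref{sec:upper} prove \eqref{eq:z}.
\end{proof}

\section{Modifications for the random magnetic field}
\label{sec:magnetic}

In case (M), the potential of a disc $\D$ of radius $r\geq1$ is chosen as
$$
\phi(x)\;=\;\sqrt g\int_{2\D}\Big(\Phi(x-w)+\frac{\log r}{2\pi}\Big)\,\Xi(dw)\,.
$$
Again $-\Delta\phi=B$ on $\D$. For $x,y\in\D$, integrating the square of the logarithmic kernel gives
$$
\E\big(\phi(x)^2\big)\;\leq\;Cr^2\,,\qquad\E\big((\phi(x)-\phi(y))^2\big)\;\leq\;C|x-y|^2\log\frac{4r}{|x-y|}\;\leq\;Cr\,|x-y|\,.
$$
Dudley's bound and Gaussian concentration then yield
\begin{equation}
\label{eq:mM}
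\P(m>t)\;\leq\;C\,e^{-ct^2/r^2}\,.
\end{equation}
So the potential now fluctuates on the order of $r$, instead of $\log r$.

\vspace{.2cm}

\begin{proof}[Proof of the upper bound in \eqref{eq:spike}]
Let $\Gamma=|\log E|$ and apply Proposition~\ref{prop:upper} with $L\in[\Gamma,2\Gamma)$. By \eqref{eq:mM}, one has $\E(k_\ell^2)\leq C\Gamma^2$ for all $\ell\leq L$. For small $E$, the bound in \eqref{eq:T} shows that $\tau_\ell>s$ implies $m_\ell\geq\Gamma/3$. This has probability at most $Ce^{-c\Gamma^2/\ell^2}$. With the Cauchy-Schwarz inequality, \eqref{eq:upper} becomes
$$
\ND(E)\;\leq\;\frac C\Gamma\,+\,\frac C\Gamma\sum_{\ell<L}\frac{\Gamma^2}{\ell^2}\,e^{-c\Gamma^2/\ell^2}\,+\,Ce^{-c\Gamma^2}\;\leq\;\frac{C'}\Gamma\,,
$$
because the sum runs over powers of $2$.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:spike}]
Let $L$ be a large integer and $\D$ the disc of radius $L$ around $0$. By \eqref{eq:mM}, there is a constant $C_2$ such that $m\leq C_2L$ with probability at least $\frac12$.

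For $b>0$, shift $\Xi$ by the function $4b\,(\sqrt g\,L)^{-1}\one_{2\D}$, whose $L^2$-norm does not depend on $L$. On $\D$ this adds to $\phi$ a smooth radial function with Laplacian $-4b/L$, which equals $-b|x|^2/L$ up to a constant. By the Cameron-Martin formula and the Cauchy-Schwarz inequality, the following thus holds with probability at least $c(b)>0$, uniformly in $L$. After subtracting a constant from $\phi$,
\begin{equation}
\label{eq:well}
\big|\phi(x)+b|x|^2/L\big|\;\leq\;C_2L\qquad\mbox{on }\D\,.
\end{equation}

Assume \eqref{eq:well} and take $\chi$ as in Section~\ref{sec:lower}. Consider the $L$-dimensional space of functions $f=\chi e^\phi P$, where $P$ is a holomorphic polynomial of degree less than $L$. By \eqref{eq:AC}, $Df$ is supported in $|x|\geq L/2$, so
$$
\|Df\|\;\leq\;C\,e^{(C_2-b/4)L}\,\|P\|_{L^2(\D)}\,.
$$
On the other hand, orthogonality of the monomials gives
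$$
\|f\|\;\geq\;e^{-(C_2+b/16)L}\,\|P\|_{L^2(\frac14\D)}\;\geq\;e^{-(C_2+b/16)L}\,4^{-L}\,\|P\|_{L^2(\D)}\,.
$$
Fix $b$ so large that these bounds imply $\|Df\|<e^{-L}\|f\|$ for $P\neq0$. Then \eqref{eq:ND} gives
$$
\ND\big(e^{-L}\big)\;\geq\;\frac{c(b)\,L}{(2L)^2}\,.
$$
Since $\ND$ is non-decreasing, the lower bound in \eqref{eq:spike} follows. This completes the proof of Theorem~\ref{theo:Dirac}.
\end{proof}

\end{document}
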